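# Right inverses, covering and local times without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an entropy obstruction to the range of a Lévy process containing an interval, that is, to the path having any right inverse, monotone or not. It is sharp for balanced and for sectorial processes. The proof rests on a multiscale lower bound for the cover time of an arbitrary finite Markov chain. The method also characterises joint continuity of the local times of non-symmetric Markov processes with continuous potential density, a problem left open by Eisenbaum and Kaspi. Finally, it extends the Ding–Lee–Peres formula for blanket times to all non-reversible continuous-time chains.

## 1. Results

Throughout, c and C are positive constants, absolute unless stated otherwise, and T_x is the hitting time of x. Talagrand's functional is

$$\gamma_2(U,d)=\inf\ \sup_{x\in U}\sum_{n\ge0}2^{n/2}\operatorname{diam}_d A_n(x).$$

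The infimum is over increasing sequences of partitions of U, starting with {U}, with at most 2^{2^n} cells at level n. The level-n cell containing x is A_n(x).

### 1.1 Right inverses of Lévy processes

Let X be a real Lévy process with E e^{iξX_t} = e^{−tψ(ξ)}. A right inverse on an interval J is a map K with X_{K_x} = x for x ∈ J. *Increasing* right inverses are understood through the work of Evans, Winkel, Doney–Savov and Savov–Winkel [1–4]. Without monotonicity one meets an older question: when does the range of X contain an interval?

If X does not hit points, its range is Lebesgue-null. Mountford and Port [5] settled the bounded variation case. What remains is:

**(L)** X has unbounded variation and ∫ Re (1+ψ(ξ))^{−1} dξ < ∞.

Under (L), points are regular and X has occupation densities L_t^x. The 1-resolvent density u is continuous and positive, and

$$g(x):=1-\mathbb E e^{-T_x}=1-u(x)/u(0);$$

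see [6, Chapters II and V]. Put g_∧(x) = min(g(x), g(−x)), g_∨(x) = max(g(x), g(−x)), and

$$I(f)=\int_0^1\sqrt{\log\frac1{\operatorname{Leb}\{|x|\le 1/2:\ f(x)\le\varepsilon^2\}}}\,d\varepsilon .$$

The Barlow–Hawkes theorem [7, 8] says that L has a jointly continuous version if and only if I(g_∨) < ∞. In that case X[0,t] contains a neighbourhood of 0, since L_t^0 > 0. In the other direction, Kesten [9] and Pruitt–Taylor [10] proved that the range is nowhere dense for particular Cauchy-like processes, and Barlow [11] proved zero–one laws. I know of no general converse in the literature.

**Theorem 1.** Assume (L).

**(a)** If I(g_∧) = ∞, then a.s. X[0,t] is nowhere dense for every t. In particular X has no right inverse on any interval.

**(b)** Suppose X is *balanced*, meaning g(x) ≍ g(−x) near 0, or *sectorial*, meaning |Im ψ| ≤ Λ(1+Re ψ) for some Λ. If I(g_∨) < ∞, then a.s. X[0,t] contains an interval for every t > 0. If I(g_∨) = ∞, then a.s. it is nowhere dense for every t.

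**(c)** With no further hypothesis, if I(g_∨) = ∞, then a.s. ess inf_{x∈J} L_t^x = 0 for every t and every interval J.

**Corollary.** Let X have no Gaussian part, any drift, and Lévy density c_± x^{−2}(log log(1/|x|))^a for small ±x > 0, where c_+ ≠ c_− are both positive. Then its range contains an interval if and only if a > 2.

Some hypothesis is needed in (b). The Cauchy process with no positive jumps covers intervals although I(g_∨) = ∞. Theorem 1 does not decide covering for non-sectorial processes with I(g_∧) < ∞ = I(g_∨).

### 1.2 Continuity of local times

Let X be a Borel right process on a locally compact separable metric space E, with every point regular for itself. Assume its local times can be normalised so that

$$u(x,y)=\mathbb E_x\int_0^\infty e^{-t}\,dL^y_t$$

is finite and continuous. Put d(x,y)² = u(x,x) + u(y,y) − u(x,y) − u(y,x).

Joint continuity of L was characterised for Lévy processes in [7, 8], and for strongly symmetric processes by Marcus and Rosen [12]. Eisenbaum and Kaspi [13] state the general problem as open. They, and later Marcus and Rosen [14], proved that a majorizing measure condition is sufficient. We prove necessity, without assuming symmetry, duality or recurrence.

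**Theorem 2.** The following are equivalent.

1. For every z, the field (L_t^x) has a P_z-modification that is continuous on E × [0,∞).
2. Every x ∈ E has neighbourhoods U with γ₂(U,d) arbitrarily small.

When u(x,y) + u(y,x) is a covariance, these hold if and only if the centred Gaussian process with that covariance has a continuous modification.

### 1.3 Finite Markov chains

Let X be an irreducible continuous-time chain on a finite set V, with |V| ≥ 2 and stationary law π. Set

$$H(x,y)=\mathbb E_xT_y,\qquad R(x,y)=H(x,y)+H(y,x),\qquad L_t^x=\frac1{\pi_x}\int_0^t 1_{\{X_s=x\}}ds,$$

and Γ = γ₂(V,√R)². Let t_cov be the expected time to visit all states. For δ ∈ (0,1), let t_bl(δ) be the expectation of τ_bl = inf{t > 0 : min_x L_t^x ≥ δt}. Both are maximised over the starting point.

For a symmetric function ρ ≥ 0 vanishing on the diagonal, put

$$\mathcal J(\rho)=\sup_\mu\sum_x\mu(x)\int_0^\infty\sqrt{\log\frac1{\mu\{y:\rho(x,y)\le\varepsilon^2\}}}\,d\varepsilon ,$$

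where μ ranges over probability measures on V.

Write H(ν,ν′) = Σ ν(x)ν′(y)H(x,y). The chain is *Λ-sectorial* if, for all real ν, ν′ of total mass zero,

$$H(\nu,\nu')^2\le\Lambda^2H(\nu,\nu)H(\nu',\nu').\tag{1}$$

This is the usual sector condition on the generator Q: if −Qf = ν/π and −Qf′ = ν′/π, then ⟨−Qf,f′⟩_π = −H(ν,ν′). Reversible chains have Λ = 1.

Ding, Lee and Peres [15] proved t_cov ≍ Γ ≍_δ t_bl(δ) for reversible chains, using an isomorphism theorem that requires symmetry. Lehec [16] recovered part of this by elementary means. The classical lower bound for general chains is the single-scale bound of Matthews [17].

**Theorem 3.** For every such chain:

**(a)** c 𝒥(H∧Hᵀ)² ≤ t_cov ≤ C 𝒥(H∨Hᵀ)², with minimum and maximum taken entrywise.

**(b)** If the chain is Λ-sectorial, then c_Λ Γ ≤ t_cov ≤ CΓ.

**(c)** cδΓ ≤ t_bl(δ) ≤ CΓ/(1−δ)².

The lower bounds are the new part. On the directed n-cycle, t_cov = n−1 while Γ ≍ n log n, so (b) needs a hypothesis.

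### 1.4 Tools and credit

We use two standard facts about a finite metric space (V,d) [18, Chapters 2–3].

- **(T1)** 𝒥(d²) ≍ γ₂(V,d). The left side is Fernique's functional.
- **(T2)** If random elements of a normed space satisfy P(‖Z^x−Z^y‖ > v) ≤ 2exp(−v²/d(x,y)²), then E max_{x,y} ‖Z^x−Z^y‖⁴ ≤ Cγ₂(V,d)⁴.

The plan is to run Talagrand's growth argument directly on the square root of the cover time. Lemma 1 replaces Gaussian concentration; for earlier concentration results see Aldous [19] and, in the reversible case, Zhai [20]. Lemma 2 replaces Sudakov minoration. The greedy partition in Section 3 follows ideas of Talagrand and van Handel [21].

## 2. Three estimates for finite chains

Sections 2–5 use the setting of Section 1.3. For a base point o, let τ_s = inf{t : L_t^o > s}. We recall two identities [22, Chapter 2]:

- E_o L_T^x = E_o T for every integrable stopping time T with X_T = o.
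- G(x,y) := E_x L^y_{T_o} = H(x,o) + H(o,y) − H(x,y). In particular, R(x,y) = E_x L^x_{T_y}.

Under P_o, the process s ↦ (L^x_{τ_s})_{x≠o} is compound Poisson. Its x-coordinate jumps at rate 1/R(o,x), by exponential amounts of mean R(o,x). The Markov property within an excursion gives Cov(L^x_{τ_s}, L^y_{τ_s}) = s(G(x,y)+G(y,x)). Hence

$$\mathbb E_oL^x_{\tau_s}=s,\qquad \operatorname{Var}_o(L^x_{\tau_s}-L^y_{\tau_s})=2sR(x,y).\tag{2}$$

Fix a threshold θ ≥ 0. For o ∈ A ⊂ V define

$$\sigma(A)=\inf\{t:\ L_t^x>\theta\text{ for all }x\in A\},\qquad m(o,A)=\mathbb E_oL^o_{\sigma(A)},\qquad m_*=\max_o m(o,V).$$

For θ = 0, σ(A) is the cover time of A. By the first identity above, m(o,A) is the mean time of the first visit to o at or after σ(A). It increases with A, and it is at least θ and at least R(o,x) for each x ∈ A. For θ = 0 we have t_cov ≤ m_* ≤ 2t_cov.

**Lemma 1 (concentration).** Suppose o ∈ A, R(o,·) ≤ Δ on A, and 0 < ℓ ≤ m(o,A). Then for all z ∈ V and v > 0,

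$$\mathbb P_z\big(L^o_{\sigma(A)}<\ell-v\big)\le2\exp\big(-v^2/(8\ell\Delta)\big).$$

*Proof.* For w ∈ [0,∞)^A, let σ_w = inf{t : w_x + L_t^x > θ for all x ∈ A} and a(w) = E_o L^o_{σ_w}. The function a is nonincreasing. It is continuous along increasing sequences, because inverse local times are right-continuous. So

$$Y_t=a(0)-a\big((L_t^x)_{x\in A}\big)$$

is adapted, nondecreasing and left-continuous. It equals m(o,A) for t > σ(A).

For y ∈ A and ε ≥ 0 we have

$$a(w)\le R(o,y)+\varepsilon+\mathbb E_y\,a(w+L_{\tau_\varepsilon}).\tag{3}$$

To see this, start at o and wait until y is hit, discarding the progress made. Then run for the shifted time τ_ε, and then finish the task. The three terms bound the mean local time at o in the three stages.

Thus a(w) − E_y a(w+L_{τ_ε}) is at most ε for y = o, and at most Δ+ε for y ∈ A. The second bound extends to all y ∈ V by stopping on entry to A.

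Fix s > 0 and put ε = s/N. Cut [0,τ_s] into blocks at the times τ_0, τ_ε, τ_{2ε}, …. Let J be the increment of Y over one block, and condition on the past at the start of that block. By (3), EJ ≤ Δ for the initial block [0,τ_0], and EJ ≤ ε for the others.

Stop at the infimum of the times when the increment exceeds b ≥ 0. By left-continuity, the increment at that time is at most b, and that time precedes the end of the block exactly when J > b. The strong Markov property and (3) give

$$\mathbb E(J-b)^+\le(\Delta+\varepsilon)\,\mathbb P(J>b).$$

As in Garsia's energy inequality, integrate against b^{k−2}db, for k ≥ 2. By induction, EJ^k ≤ k!(Δ+ε)^{k−1}EJ. Therefore

$$\mathbb Ee^{\lambda J}\le1+\frac{\lambda\,\mathbb EJ}{1-\lambda(\Delta+\varepsilon)}.$$

Multiply over the blocks and let N → ∞. For 0 ≤ λΔ ≤ 1/2,

$$\mathbb E_ze^{\lambda Y_{\tau_s}}\le\frac1{1-\lambda\Delta}\exp\frac{\lambda s}{1-\lambda\Delta}\le2e^{\lambda s+2\lambda^2s\Delta}.$$

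We may assume v < ℓ. Take s = ℓ−v and λ = v/(4ℓΔ). The event in the lemma implies Y_{τ_s} ≥ ℓ, and Markov's inequality finishes the proof. ∎

Call A an **r-cluster** if |A| ≥ 2 and r ≤ R(x,y) ≤ 4r for all distinct x,y ∈ A.

**Lemma 2 (minoration).** If A is an r-cluster with |A| = 2^k, o ∈ A and s ≥ kr, then

$$\mathbb E_o\max_{x\in A}(s-L^x_{\tau_s})\ge c\sqrt{srk}.$$

*Proof.* Put b = s/k ≥ r. The vectors ξ_j(x) = L^x_{τ_{jb}} − L^x_{τ_{(j−1)b}} − b, for 1 ≤ j ≤ k, are independent and centred.

For x ≠ y let D = ξ_j(x) − ξ_j(y). By (2), 2br ≤ ED² ≤ 8br. The compound Poisson description bounds the fourth cumulant of D by 48b(4r)³, so ED⁴ ≤ Cb²r². Hölder's inequality gives E|D| ≥ c√(br). Since D is centred, its median M satisfies |M| ≤ E|D−M|. Hence

$$\mathbb E|D-M|\ge\tfrac12\mathbb E|D|\ge c\sqrt{br}.$$

Run a knockout tournament on A. In round j, pair the survivors using only information from earlier rounds. In a pair (x,y), let x win if D < M and y win if D > M. Break ties at random, so that each wins with probability exactly 1/2.

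Condition on the earlier rounds. The winner's ξ_j has mean −E|D−M|/2. The winner's earlier sum ξ_1+…+ξ_{j−1} has mean equal to the average of that sum over the pair. So each round lowers the expected average sum of the survivors by at least c√(br). The champion x satisfies E(L^x_{τ_s} − s) ≤ −ck√(br) = −c√(srk). ∎

Write B(x,r) = {y : R(x,y) ≤ r}.

**Lemma 3 (growth).** There is an absolute integer p ≥ 1 with the following property. Let A be an r-cluster with |A| ≥ 2^k, k ≥ 1, and let o ∈ A. If m(x, B(x,2^{−p}r)) ≥ ℓ ≥ 2kr for all x ∈ A, then

$$m(o,B(o,8r))\ge\ell+c\sqrt{\ell rk}.$$

*Proof.* We may assume |A| = 2^k. Put Δ = 2^{−p}r and

$$C_x=L^x_{\sigma(B(x,\Delta))},\qquad S=L^o_{\sigma(B(o,8r))},\qquad W_s=\max_{x\in A}(s-L^x_{\tau_s}).$$

Each B(x,Δ) lies in B(o,8r), and σ(B(o,8r)) ≤ τ_S. Hence

$$S=W_S+\min_xL^x_{\tau_S}\ge W_S+\min_xC_x .$$

Lemma 1, applied with each base point x, and a union bound give E_o min_x C_x ≥ ℓ − C√(ℓΔk).

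In the filtration (F_{τ_s}), W is a submartingale with 0 ≤ W_s ≤ s, and S is an integrable stopping time. Take s = ℓ/2. Optional stopping gives

$$\mathbb E_oW_S\ge \mathbb E_oW_{S\wedge s}\ge\mathbb E_oW_s-s\,\mathbb P_o(S<s).$$

Since S ≥ C_o, Lemma 1 bounds the last term by ℓe^{−ℓ/(32Δ)} ≤ 32Δ ≤ 32√(ℓΔk). With Lemma 2 we obtain

$$\mathbb E_oS\ge\ell+(c-C2^{-p/2})\sqrt{\ell rk}.$$

Choose p large. ∎

## 3. From one scale to all scales

**Proposition 4.** Let ρ be symmetric with 0 ≤ ρ ≤ R, and let κ ∈ (0,1]. Suppose that

$$m(o,A)\ge\kappa\,\beta^{3/4}\,r\log|A|\tag{S}$$

whenever A is an r-cluster, o ∈ A, β ∈ (0,1], and ρ ≥ βr on distinct pairs of A. Then 𝒥(ρ)² ≤ Cm_*/κ.

Any exponent below 1 would do in place of 3/4. The function ρ need not satisfy the triangle inequality.

*Proof.* Let r_0 = max R ≤ m_* and r_i = 2^{−i}r_0 for i ∈ ℤ. Put

$$\Phi_i(x)=\sqrt{m(x,B(x,r_i))},\qquad \omega_i(x)=\Phi_{i-3}(x)-\Phi_{i+p}(x)+\sqrt{r_i}.$$

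Since Φ_i(x) is nonincreasing in i, telescoping gives

$$\sum_{i\ge1}\omega_i(x)\le C\sqrt{m_*}\qquad\text{for every }x.\tag{4}$$

*Step 1: clusters.* We claim that if A is an r_i-cluster with ρ ≥ βr_i on distinct pairs, then

$$\kappa\beta^{3/4}r_i\log|A|\le C\max_{x\in A}\omega_i(x)^2.\tag{5}$$

Choose o ∈ A minimising Φ_{i+p}. Write r = r_i, ℓ = Φ_{i+p}(o)², M = Φ_{i−3}(o)² and k = ⌊log₂|A|⌋. There are three cases.

- If ℓ ≥ 2kr, Lemma 3 gives √M − √ℓ ≥ c√(rk), which proves (5).
- If 2r ≤ ℓ < 2kr, apply Lemma 3 with ⌊ℓ/(2r)⌋ in place of k. It gives M ≥ (1+c)ℓ, so ω_i(o)² ≥ cM.
- If ℓ < 2r, then ω_i(o)² ≥ M/2 directly.

In the last two cases, (5) follows from M ≥ m(o,A) and (S).

*Step 2: separated sets.* Fix j ≥ 1 and, for a large absolute constant C₁, put

$$w_j(x)=\frac{C_1}\kappa\sum_{i=1}^j2^{3(j-i)/4}\,\frac{\omega_i(x)^2}{r_i}.$$

We claim that every F ⊂ V with ρ > 2r_j on distinct pairs satisfies

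$$\sum_{x\in F}e^{-w_j(x)}\le2^j.\tag{6}$$

Starting from {F} at level 0, we build nested partitions whose level-i cells have R-diameter at most 2r_i. Given a cell of level i−1, choose x_1 in it minimising ω_i, and remove the part of the cell lying in B(x_1,r_i). Choose x_2 minimising ω_i on what remains, and continue. The removed parts are the cells of level i.

For q ≥ 2, the points x_1,…,x_q form an r_i-cluster on which ρ ≥ 2^{−(j−i)}r_i. Every x in the q-th part has ω_i(x) ≥ max_{n≤q} ω_i(x_n). By (5), the i-th term of w_j(x) is therefore at least 2 log q.

Cells of level j are singletons, because R ≥ ρ > 2r_j on distinct pairs of F. So each x ∈ F is determined by its j successive part numbers. The sum in (6) is thus at most (Σ_q q^{−2})^j ≤ 2^j.

*Step 3: averaging.* Fix a probability measure μ, and let N_j(x) = {y : ρ(x,y) ≤ 2r_j}. We use the Caro–Wei random independent set. Give each x in the support of μ an independent exponential clock of rate μ(x). Let F consist of those x whose clock rings first within N_j(x).

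Then ρ > 2r_j on distinct pairs of F, and P(x ∈ F) = μ(x)/μ(N_j(x)). Taking expectations in (6) gives ∫e^Z dμ ≤ 1, where

$$Z(x)=\log\frac1{\mu(N_j(x))}-w_j(x)-j\log2.$$

Thus ∫Z⁺dμ ≤ 1, and

$$\int\sqrt{\log\frac1{\mu(N_j(x))}}\,\mu(dx)\le\int\sqrt{w_j}\,d\mu+\sqrt j+1.$$

In the definition of 𝒥(ρ), the integrand vanishes for ε² ≥ r_0. Split the remaining range into r_{j−1} ≤ ε² < r_{j−2}, for j ≥ 2. The expression under the supremum is then at most

$$2\sum_{j\ge2}\sqrt{r_j}\Big(\int\sqrt{w_j}\,d\mu+\sqrt j+1\Big)\le\frac C{\sqrt\kappa}\int\sum_{i\ge1}\omega_i\sum_{j\ge i}2^{-(j-i)/8}\,d\mu+C\sqrt{r_0}.$$

Now apply (4). ∎

## 4. Single-scale estimates

We verify (S) in three situations. Matthews' bound gives (S) with exponent 1, which is not enough. The next lemma improves the exponent.

**Lemma 5.** Let θ = 0, let A be an r-cluster, and let o ∈ A and β ∈ (0,1]. Let A′ ⊂ A be nonempty, with H(x,y) ≥ βr for all distinct x,y ∈ A′. Then

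$$m(o,A)\ge c\beta^{3/4}r\log(2|A'|).$$

In particular, (S) holds for ρ = H∧Hᵀ with an absolute κ.

*Proof.* Put q = ⌈β^{−1/3}⌉ + 1 ≤ 3β^{−1/3} and η = β^{2/3}r/18. We first show that E_zσ(F) ≥ η for every z and every q-element set F ⊂ A′.

Suppose not, so that E_zσ(F) < r/(2q²). Orient each pair of F as x → y in such a way that H(y,x) ≥ r/2. Since E_zσ(F) ≥ P_z(T_y < T_x)H(y,x), each pair is discovered in the wrong order with probability at most q^{−2}. So with probability at least 1/2, the set F is discovered in one fixed order x_1,…,x_q.

Let E_i be the event that the first i points discovered are x_1,…,x_i, in that order. It is determined at time T_{x_i} and has probability at least 1/2. Moreover

$$\sigma(F)\ge\sum_{i<q}1_{E_i}\,(T_{x_{i+1}}-T_{x_i}).$$

Hence E_zσ(F) ≥ (q−1)βr/2 ≥ η, a contradiction.

Following Matthews, now order A′ uniformly at random, independently of the chain. Let A_j consist of its first (2q)^j points, for 0 ≤ j ≤ N := ⌊log|A′|/log(2q)⌋.

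Given the path and A_j, each of the q last-discovered points of A_j lies in A_{j−1} with probability 1/(2q). So with probability at least 1/2, at least q points of A_j are unvisited at time σ(A_{j−1}). By the strong Markov property, E_o[σ(A_j) − σ(A_{j−1})] ≥ η/2. Therefore

$$m(o,A)\ge\max(N\eta/2,\,r)\ge\frac{(N+1)\eta}4\ge\frac{\eta\log(2|A'|)}{8\log(2q)}.$$

Finally, β^{2/3}/log(2q) ≥ cβ^{3/4}. ∎

**Lemma 6.** If θ = 0 and the chain is Λ-sectorial, then (S) holds for ρ = R, with κ depending only on Λ.

*Proof.* Choose an integer M and a number β ∈ (0,1/4) such that

$$\tfrac12(1-1/M)-8\beta>\Lambda(1/M+8\beta).$$

In an r-cluster A, call a pair *close* if min(H(x,y),H(y,x)) < βr. We claim that no N points are pairwise close, for some N = N(Λ).

Suppose N such points exist. Order them, and colour the pair x < y by (⌊H(x,y)/(βr)⌋, ⌊H(y,x)/(βr)⌋). The number of colours depends only on β. For N large, Ramsey's theorem gives a monochromatic set x_1,…,x_{3M}. After reversing its order if necessary, there is a ≥ r/2 with

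$$|H(x_i,x_j)-a1_{\{i>j\}}|\le\beta r\le2\beta a\qquad\text{for all }i,j.$$

Let μ₁, μ₂, μ₃ be uniform on the three consecutive blocks of M points. Put ν = μ₁−μ₂ and ν′ = μ₂−μ₃. Up to errors of at most 8βa, both H(ν,ν) and H(ν′,ν′) equal −a/M, and H(ν,ν′) equals −a(1−1/M)/2. This contradicts (1) and proves the claim.

By the Erdős–Szekeres bound on Ramsey numbers, A contains at least ⌊|A|^{1/N}⌋ points with no close pair. Lemma 5 gives m(o,A) ≥ cβ^{3/4}N^{−1} r log|A|. ∎

**Lemma 7.** If θ > 0, then for every chain (S) holds for ρ = R, with κ = c/log(em_*/θ).

*Proof.* Let A be an r-cluster of size n. Observe the chain on A, using the clock Σ_{x∈A}L^x. The resulting chain has uniform invariant measure. Call its jump rates q(x,y), and put q_x = Σ_{y≠x} q(x,y).

Its Dirichlet energy equals that of the electrical network with conductances c_{xy} = (q(x,y)+q(y,x))/2. The function z ↦ P_z(T_x < T_y) has energy 1/R(x,y), the rate of escape from x to y. Hence q_x ≥ 1/(4r), and Dirichlet's principle gives R(x,y) ≤ R_eff(x,y). Foster's theorem (also used in [15]) says that Σ_{{x,y}} c_{xy}R_eff(x,y) = n−1. It follows that

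$$\sum_xq_x\le2(n-1)/r.$$

Let m = m(o,A) and s = 4m. By Markov's inequality, with P_o-probability at least 3/4 we have L^x_{τ_s} > θ for all x ∈ A.

For x ≠ o, let N_x count the visits of the observed chain to x before L^o reaches s. Given these counts, the L^x_{τ_s} are independent sums of N_x exponential variables of rate q_x. In particular E N_x = q_x s.

So with probability at least 1/2, we have Σ N_x ≤ 4(n−1)s/r. In that case at least (n−1)/2 points satisfy N_x ≤ N := ⌊8s/r⌋. Each of them has L^x_{τ_s} ≤ θ with conditional probability at least

$$\big(1-e^{-\theta/(4rN)}\big)^N\ge\big(\theta/(64s)\big)^N=:\alpha.$$

Thus 3/4 ≤ 1/2 + e^{−α(n−1)/2}, which gives n ≤ 4/α. Since m ≥ max(r,θ), we conclude that r log n ≤ Cm log(em/θ). ∎

Lemma 7, Proposition 4 and (T1) give, for every chain and every θ > 0,

$$\boxed{\ \Gamma\le C\,m_*\log(em_*/\theta).\ }\tag{7}$$

## 5. Proof of Theorem 3

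**Upper bounds.** These follow from standard chaining. Fix s > 0 and let Z^x = (L_t^x ∧ s)_{t≥0}, with the supremum norm. With base point x, the compound Poisson description gives

$$\mathbb E_xe^{\lambda(b-L^y_{\tau_b})}\le e^{\lambda^2bR(x,y)}\qquad(\lambda,b\ge0).$$

If Z_t^x − Z_t^y > v for some t, then b − L^y_{τ_b} > v for some b ≤ s. Local time at y gathered before T_x only makes this event less likely. Doob's inequality therefore gives, for every z,

$$\mathbb P_z(\|Z^x-Z^y\|>v)\le2\exp\big(-v^2/(4sR(x,y))\big).\tag{8}$$

By (T2),

$$\mathbb E_z\max_{x,y}\|Z^x-Z^y\|^4\le Cs^2\Gamma^2.\tag{9}$$

At time s, some x has L_s^x ≥ s. Hence P_z(τ_bl > s) ≤ CΓ²s^{−2}(1−δ)^{−4}. Integrating in s gives t_cov ≤ t_bl(δ) ≤ CΓ/(1−δ)². All three upper bounds follow, using (T1) and R ≤ 2(H∨Hᵀ).

**Lower bounds in (a) and (b).** Take θ = 0 and combine Proposition 4 with Lemma 5, or with Lemma 6 and (T1).

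**Lower bound in (c).** Let Δ = max R and ε = c₀δ, where c₀ is a small absolute constant. Since t_bl(δ) ≥ max H ≥ Δ/2, we may assume Δ ≤ εΓ.

For s ≥ Δ/8 take θ = δs/2, and choose o attaining m_*. From (7) and log(ex) ≤ x we get m_* ≥ c√(δsΓ). If τ_bl ∈ [s,2s], then σ(V) ≤ 2s. Also E_zL^o_{2s} ≤ 2s+Δ. So Lemma 1 gives

$$\mathbb P_z(s\le\tau_{\rm bl}\le2s)\le\mathbb P_z\big(L^o_{\sigma(V)}<\tfrac{m_*}2\big)+\mathbb P_z\big(L^o_{2s}\ge\tfrac{m_*}2\big)\le\frac{C(s+\Delta)}{m_*}\le C\sqrt{\frac s{\delta\Gamma}}.$$

Summing over s = 2^iΔ/8 ≤ εΓ gives P_z(Δ/8 ≤ τ_bl ≤ εΓ) ≤ 1/4, if c₀ is small.

Choose z,y maximising H. The Markov property gives H(z,y) ≤ Δ/8 + H(z,y)P_z(T_y > Δ/8). Hence P_z(T_y > Δ/8) ≥ 3/4, and so P_z(τ_bl > εΓ) ≥ 1/2. ∎

## 6. Proof of Theorem 2

**Traces.** Suppose a strong Markov process has local times at the points of a finite set A, with L_t^x/t → 1 a.s. for each x ∈ A. Time-change it by the inverse of |A|^{−1}Σ_{x∈A}L^x. This *trace* is an irreducible chain on A with uniform stationary law. Its local times, in the sense of Section 1.3, are the time-changed L^x. So R(x,y) = E_xL^x_{T_y} and m(o,A) can be computed from the original process.

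**Reduction to a recurrent process.** We use a version of Le Jan's restarting device; see [13, 14]. Let ν be a probability measure of full support. At the times of an independent rate-one Poisson process, restart X from ν.

The function v(y) = ∫ν(dx)u(x,y) is positive. It is continuous because u(x,y) ≤ u(y,y). Divide the local time at y by v(y). The rescaled local times, still written L^y, gain mean 1 between successive restarts, so L_t^y/t → 1.

Put G(x,y) = u(x,y)/v(y), with G = 0 at the cemetery. Since ∫ν(dx)G(x,y) = 1 for every y, the process

$$G(X_t,x)-G(X_t,y)+L^x_t-L^y_t$$

is a martingale. Stopping it at T_y under P_x gives

$$R(x,y)=\frac{u(x,x)-u(y,x)}{v(x)}+\frac{u(y,y)-u(x,y)}{v(y)}.$$

Both numerators are nonnegative. So R is continuous, and R ≍ d² on each compact set.

**(1) ⇒ (2).** Fix x, and take θ > 0 so small that, with P_x-probability at least 3/4, L^x reaches 2θ before the first restart. By joint continuity, x has a deterministic relatively compact neighbourhood U with the following property: with probability at least 1/2, all the L^y with y ∈ U exceed θ when L^x reaches 2θ.

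Let A ⊂ U be finite and contain x. Successive blocks of local time 2θ at x are independent, so m(x,A) ≤ 4θ. For o ∈ A we have

$$m(o,A)\le m(x,A)+R(o,x)\le 2m(x,A)\le8\theta.$$

Applying (7) to the trace on A gives γ₂(A,√R)² ≤ Cθ.

By a compactness argument on cell labels, γ₂ of a set is the supremum of γ₂ over its finite subsets. Hence γ₂(U,√R)² ≤ Cθ. As θ is arbitrarily small, and all the sets U may be taken inside one compact set, (2) follows.

**(2) ⇒ (1).** This direction is essentially known [13, 14], but we include the argument. Let D ⊂ E be countable and dense. Fix s and define Z^y as in Section 5. By taking traces, (8) and (9) apply.

Let U be open and relatively compact, with γ₂(U,√R) < ε. There are sets D_n ⊂ U∩D with |D_n| ≤ 2^{2^n}, and maps π_n : U∩D → D_n, such that Σ_n 2^{n/2}√R(y,π_n y) ≤ ε for every y.

By (8) and the Borel–Cantelli lemma, there is an a.s. finite n₀ such that

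$$\|Z^a-Z^b\|\le C\sqrt{s2^nR(a,b)}\qquad\text{for } n\ge n_0,\ a,b\in D_n\cup D_{n+1}.$$

Also Z^{π_n y} → Z^y in probability. Summing along the chains gives, a.s.,

$$\|Z^y-Z^{y'}\|\le C\sqrt s\,\big(\varepsilon+2^{n_0/2}\sqrt{R(y,y')}\big)\qquad(y,y'\in U\cap D).$$

For each ε, countably many such sets U cover E. So a.s., for every integer s, the map y ↦ Z^y extends continuously from D to E.

For fixed t and y₀ ∈ U∩D, (9) gives

$$\mathbb P_z\Big(\sup_{y\in U\cap D}L^y_t\ge s\Big)\le\mathbb P_z(L_t^{y_0}\ge s/2)+C\varepsilon^4s^{-2}\longrightarrow0\qquad(s\to\infty).$$

So the truncation at s can be removed. By (8), the resulting continuous field is a modification of L. The event of no restart before time t has positive probability and is independent of the original process. Conditioning on it proves (1).

**The Gaussian formulation.** The Gaussian process has canonical metric √2·d. By the majorizing measure theorem [18], (2) says that it is a.s. continuous at each fixed point. By the Itô–Nisio theorem that its oscillation function is deterministic [23, §5.3], this is equivalent to sample continuity. ∎

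## 7. Proof of Theorem 1

**Passing to the circle.** Consider X modulo 1. It has hitting times T̄_x and local times L̄^x = Σ_k L^{x+k}. Put h(x) = E T̄_x. This function is bounded, because sup_{|x|≤1/2} g(x) < 1.

We claim that h ≍ g on [−1/2,1/2]. Let ζ be an independent exponential time of mean 1, and put

$$\bar g(x)=\mathbb P(\bar T_x>\zeta)=\mathbb E(\bar T_x\wedge\zeta).$$

Then ḡ ≤ h ≤ (1+sup h)ḡ and ḡ ≤ g. For the remaining inequality, take a smooth φ ≥ 0 with φ(0) = 0 and φ = 1 off (−1/2,1/2). With 𝒜 the generator of X, Dynkin's formula gives

$$g(x)\le\bar g(x)+\mathbb E\varphi(X_{\bar T_x\wedge\zeta})\le(1+\|\mathcal A\varphi\|_\infty)\,\bar g(x).$$

This proves the claim. Being subadditive and continuous at 0, h is continuous on the circle.

By renewal theory and translation invariance, L̄_t^x/t converges a.s. to a constant independent of x. The constant is 1, since L̄ is an occupation density. We can therefore form the trace on V_n = n^{−1}ℤ/ℤ.

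Its mean hitting times are exactly h(y−x). Indeed, repeat the tour 0, x, 2x, …, nx = 0 indefinitely. The trace clock is asymptotic to real time, so by the law of large numbers the tour has the same mean duration in both clocks. By translation invariance, so does each of its n legs.

**The sector condition.** Suppose X is sectorial. On the circle, the q-resolvent has density k_q E e^{−qT̄_x}, where k_q = E∫e^{−qt}dL̄_t^0. Its total mass is 1/q, so qk_q → 1 as q ↓ 0. Taking Fourier coefficients and letting q ↓ 0 gives

$$\int_0^1e^{2\pi ijx}h(x)\,dx=-1/\psi(2\pi j)\qquad(j\ne0).$$

By Fejér's theorem, for finitely supported ν, ν′ of mass zero,

$$H(\nu,\nu')=-\lim_{N\to\infty}\sum_{0<|j|<N}\Big(1-\frac{|j|}N\Big)\frac{\hat\nu(j)\overline{\hat\nu'(j)}}{\psi(2\pi j)},\qquad \hat\nu(j)=\sum_x\nu(x)e^{2\pi ijx}.$$

The Riemann–Lebesgue lemma gives |ψ(ξ)| → ∞ as |ξ| → ∞, and hence Re ψ(ξ) → ∞. Unbounded variation gives Re ψ(ξ) > 0 for ξ ≠ 0. So there is Λ′ with |1/ψ(2πj)| ≤ Λ′ Re(1/ψ(2πj)) for all j ≠ 0. By Cauchy–Schwarz, all the traces satisfy (1) with the same constant Λ′.

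**A uniform bound on m_\*.** Call a point *done* once it has been visited, if θ = 0, or once its local time exceeds θ, if θ > 0. Suppose that

(∗) for some t and some interval J, with positive probability almost every point of J is done by time t.

Cover the circle by finitely many translates y_i + J. For each i in turn, wait until y_i is hit and run for time t, repeating until almost every point of y_i + J is done. This takes a stopping time T of finite mean.

By Fubini's theorem there is a point a such that a.s. all points of a + ℚ/ℤ are done by time T. From any o ∈ a + V_n, go to 0, carry out this procedure, and return to o. This tour has mean duration at most ET + 2 sup h. By the law of large numbers, its mean local time at o is the same. By translation invariance, the traces on V_n satisfy

$$\sup_n m_*(V_n)<\infty.\tag{10}$$

**Conclusion.** Let μ_n be uniform on V_n. For a continuous f ≥ 0 on the circle,

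$$\limsup_n\mu_n\{f\le\varepsilon^2\}\le\operatorname{Leb}\{f\le\varepsilon^2\}.$$

Take f even with f(0) = 0, and ρ(x,y) = f(y−x). By Fatou's lemma, a bound on 𝒥(ρ) that is uniform in n implies I(f) < ∞. Finiteness of I is unchanged when f is replaced by a comparable function.

Suppose X[0,t] fails to be nowhere dense for some t, with positive probability. Its closure differs from it by a countable set, so (∗) holds with θ = 0. Then (10) and Theorem 3(a) give I(g_∧) < ∞. This proves (a); its last assertion follows from Baire's theorem.

Under the same supposition, I(g_∨) < ∞ if X is balanced, because then g_∧ ≍ g_∨ near 0 and g is positive elsewhere. If X is sectorial, the same conclusion follows from (10), Theorem 3(b) and (T1). The other half of (b) is the Barlow–Hawkes theorem.

If the conclusion of (c) fails, then (∗) holds for some θ > 0. Now (10), (7) and (T1) give I(g_∨) < ∞. ∎

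**Proof of the Corollary.** Put D = c_+−c_− and λ(ξ) = (log log ξ)^a. In the Lévy–Khintchine formula, substitute w = ξx and use dominated convergence. As ξ → ∞,

$$\operatorname{Re}\psi\sim\tfrac\pi2(c_++c_-)\,\xi\lambda,\qquad\operatorname{Im}\psi=D\xi\,(M+o(\lambda)).$$

Here M(ξ) = b₀ + ∫_{16}^ξ λ(v)dv/v + b₁λ(ξ) for some constants b₀, b₁. Thus M ∼ λ log ξ and M′ ∼ λ/ξ. For F = 1/(1+ψ) this gives

$$\operatorname{Re}F\sim\frac{\pi(c_++c_-)}{2D^2}\frac{M'}{M^2},\qquad\operatorname{Im}F=-\frac1{D\xi M}+o\Big(\frac{M'}{M^2}\Big).$$

So (L) holds. Fourier inversion gives

$$u(0)-u(x)=\frac1\pi\int_0^\infty\big[(1-\cos\xi x)\operatorname{Re}F-\sin(\xi x)\operatorname{Im}F\big]\,d\xi.$$

Both M′/M² and 1/(ξM) are eventually decreasing, and M is slowly varying. As x ↓ 0, integrating over large ξ,

$$\int^\infty(1-\cos\xi x)\frac{M'}{M^2}\,d\xi\sim\frac1{M(1/x)},\qquad\int^\infty\frac{\sin\xi x}{\xi M}\,d\xi\sim\frac{\pi}{2M(1/x)}.$$

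The error terms contribute o(1/M(1/x)). Hence

$$u(0)-u(\pm x)\sim\frac{c_\pm}{D^2M(1/x)}.$$

So X is balanced. The integrand of I(g_∨) is comparable to ε^{−1}(log(1/ε))^{−a/2} near 0, and this is integrable exactly when a > 2. Apply Theorem 1(b). ∎
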